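\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathcal Z}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\BC}{\mathbb C}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{ON THE MULTIPLICITIES OF NEAR-GROUP CATEGORIES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

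\begin{abstract}
We show that for each $m\geq3$ there are only finitely many near-group categories with fusion rule $(G,m|G|)$, as $G$ ranges over all finite groups. It follows that a multiplicity $m$ occurs in an infinite series exactly when $m\leq2$. We also bound the group for Haagerup--Izumi fusion rules of odd order and multiplicity at least three.
\end{abstract}

\section{Introduction and statements of results}

Our subject is the question of which near-group fusion rules are realized by categories. All categories are linear over $\BC$, and they are not assumed to be unitary.

\begin{definition}\cite{Si}
A fusion category is a near-group category if it has a unique non-invertible simple object $X$. If $G$ is its group of invertible objects, then
$$X\otimes X\simeq\bigoplus_{g\in G}g\oplus kX$$
for some $k\geq0$, and we say that the fusion rule is $(G,k)$.
\end{definition}

Thornton \cite{T1} proved that every near-group category is spherical and has a Galois conjugate with positive dimensions, and he completed the classification of the braided ones. Nikshych and Ostrik \cite[Appendix A]{O2} proved that if $k\geq|G|$, then $G$ is abelian and $k=m|G|$ for an integer $m$. We call $m$ the \emph{multiplicity}. In the remaining range $0<k<|G|$ the dimension of $X$ is an integer, and the unitary categories were classified by Izumi \cite{I3}.

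\begin{example}
(i) Multiplicity $0$ gives the Tambara--Yamagami categories \cite{TY}, which exist for all abelian groups.\\
(ii) The Yang--Lee, $E_6$ and Izumi--Xu categories have multiplicity $1$. Izumi \cite{I2} and Evans and Gannon \cite{EG} found further examples, and an infinite series was conjectured in \cite{EG}. Radchenko and Wheeler \cite{RW} have now constructed such a category whenever $G$ is a product of two cyclic groups; see also \cite{HLLPR}.\\
(iii) The fusion rule $(\BZ/3\BZ,6)$, of multiplicity $2$, is realized by exactly two unitary categories \cite[Theorem 10.19]{I3}.
\end{example}

The possible multiplicities have been determined for the trivial group and $\BZ/2\BZ$ by Ostrik \cite{O1,O2}, for $\BZ/3\BZ$ by Larson \cite{L}, for elementary abelian $2$-groups by Schopieray \cite{Sc}, and for $\BZ/4\BZ$ by Meng and Yu \cite{MY}. Schopieray, Wang and Yu \cite{SWY} study Drinfeld centers in arbitrary multiplicity. These classifications start from a given group and bound $m$. They leave open whether there are further infinite series like (i) and (ii), in which $m$ is fixed and the group grows. Our main theorem, proved in section 4, answers this for every $m$.

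\begin{theorem}\label{finite}
For each $m\geq3$ there are only finitely many near-group categories of multiplicity $m$, up to tensor equivalence. There are also only finitely many of multiplicity $2$ with $|G|$ even.
\end{theorem}

The proof is effective, and its main step is the following bound. We write $G$ additively and put $2G=\{2g\mid g\in G\}$.

\begin{theorem}\label{bound}
Let $\C$ be a near-group category with fusion rule $(G,m|G|)$. Assume that $m\geq3$, or that $m=2$ and $|G|$ is even. Then $|2G|\leq400m^4$. In particular $|G|\leq 400m^4$ if $|G|$ is odd.
\end{theorem}

Multiplicity $2$ is a real exception. In section 5 we apply Izumi's de-equivariantization \cite[Section 12]{I3} to the categories of Radchenko and Wheeler and obtain the following.

\begin{proposition}\label{two}
If $G$ is a product of two cyclic groups and $|G|\equiv3\pmod4$, then there is a near-group category with fusion rule $(G,2|G|)$.
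\end{proposition}

\begin{corollary}
There are infinitely many near-group categories of multiplicity $m$ if and only if $m\in\{0,1,2\}$. For every constant $c$, all but finitely many near-group categories with $|G|\leq k\leq c|G|$ have $k=|G|$, or have $k=2|G|$ with $|G|$ odd.
\end{corollary}

The method also applies to the other basic family of quadratic fusion rules. The \emph{Haagerup--Izumi fusion rule} of multiplicity $m$ for an abelian group $G$ has simple objects $g$ and $g\otimes X$ for $g\in G$, with
$$X\otimes g\simeq(-g)\otimes X,\qquad X\otimes X\simeq\one\oplus m\bigoplus_{g\in G}g\otimes X.$$
For $m=1$ it is realized for every cyclic group of odd order \cite{H,GSY}. In section 6 we prove the following.

\begin{theorem}\label{HI}
If a pseudo-unitary fusion category has the Haagerup--Izumi fusion rule of multiplicity $m\geq3$ for a group $G$ of odd order, then $|G|\leq2(m+1)(m+6)$.
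\end{theorem}

The idea of the proofs is to compare Frobenius--Schur indicators in the Drinfeld center with dimensions. We show that, in mean square, the indicator of a simple object is close to a fixed multiple of its dimension. An indicator has absolute value $0$ or $1$, so this forces many simple objects of the center of a large near-group category to restrict to exactly $m$ copies of $X$. A divisibility property of dimensions then gives $m^2\mid4$. The argument is in the spirit of the count of involutions by Brauer and Fowler \cite{BF}.

We do not list the finitely many categories in Theorem \ref{finite}, and we do not decide multiplicity $2$ when $|G|\equiv1\pmod 4$.

\section{Indicators are nearly proportional to dimensions}

This section proves the general estimate on which the paper rests. Throughout it, $\Z$ is a modular category with positive dimensions, and $\dim(\Z)=D^2$ with $D>0$.

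\subsection{Notation}
The facts in this subsection are standard \cite[Chapter 8]{EGNO}. Let $\cO(\Z)$ be the set of simple objects, let $\theta_Y$ be the twists, and put $T=\mathrm{diag}(\theta_Y)$. Let $S_{YW}$ be $D^{-1}$ times the trace of the double braiding of $Y$ and $W$. The matrix $S$ is symmetric and unitary, $\overline{S_{YW}}=S_{Y^*W}$, and $S_{\one Y}=\dim(Y)/D$. For each $Y\in\cO(\Z)$, the map $\chi_Y(W)=S_{WY}/S_{\one Y}$ extends to a character of the Grothendieck ring, and its values are algebraic integers. The Verlinde formula reads
\begin{equation}\label{verlinde}
\dim\Hom(Z,V\otimes W)=\sum_{Y\in\cO(\Z)}\chi_Y(V)\chi_Y(W)S_{\one Y}\overline{S_{ZY}}\qquad(Z\in\cO(\Z)).
\end{equation}

Let $U$ be the group of invertible objects of $\Z$, and let $U[2]$ be its $2$-torsion. We write $AY$ for $A\otimes Y$ when $A\in U$. The restriction $\xi_Y$ of $\chi_Y$ to $U$ is called the \emph{charge} of $Y$. We have
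$$S_{AW,Y}=\xi_Y(A)S_{WY},\qquad\chi_A(Y)=\xi_Y(A)\dim(Y),\qquad\theta_{AY}=\theta_A\theta_Y\xi_Y(A).$$
The charge grades $\Z$ by the character group of $U$, and each component has dimension $D^2/|U|$.

\subsection{Generalized indicators}
We need the following formula of Ng and Schauenburg.

\begin{theorem}\cite[Section 5]{NS}\label{NS}
Let $\C$ be a spherical fusion category, and let $F:\Z(\C)\to\C$ be the forgetful functor. For simple objects $Z\in\Z(\C)$ and $V\in\C$, the number
$$\nu_\C^Z(V)=\sum_{Y\in\cO(\Z(\C))}\overline{S_{ZY}}\,\theta_Y^2\,[F(Y):V]$$
is the trace of an operator of finite order on $\Hom(F(Z),V\otimes V)$. For $Z=\one$ it is the Frobenius--Schur indicator of $V$.
\end{theorem}

Put $P=\overline S\,T^2S$, a symmetric unitary matrix. For $Z\in\cO(\Z)$ and any object $W$ of $\Z$, define
\begin{equation}\label{nu}
\nu^Z(W)=\sum_{Y\in\cO(\Z)}\overline{\chi_Y(W)}\,P_{ZY}\overline{P_{\one Y}}.
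\end{equation}

\begin{lemma}\label{P}
Let $Y,Z,W\in\cO(\Z)$ and $A\in U$.\\
(a) $\nu^Z(W)$ is a sum of $\dim\Hom(Z,W\otimes W)$ roots of unity.\\
(b) $P_{A,Y}=P_{\one,A^{-1}Y}$ and $P_{Z,A^2Y}\overline{P_{\one,A^2Y}}=\xi_Z(A)P_{ZY}\overline{P_{\one Y}}$.\\
(c) If $\Z=\Z(\C)$, then $DP_{Z\one}=\sum_{V\in\cO(\C)}\dim(V)\,\nu^Z_\C(V)$.
\end{lemma}

\begin{proof}
(a) Apply Theorem \ref{NS} to $\Z$, whose center is $\Z\boxtimes\Z^{\mathrm{rev}}$, and to the object $Z\boxtimes\one$. The resulting number is
$$\sum_{R,R'\in\cO(\Z)}\overline{S_{ZR}}\,S_{\one R'}\,\theta_R^2\,\theta_{R'}^{-2}\dim\Hom(W,R\otimes R').$$
Insert \eqref{verlinde}. The sum over $R$ gives $P_{ZY}$. The sum over $R'$ gives $\overline{P_{\one Y}}$, after replacing $R'$ by its dual. This is \eqref{nu}.

(b) We have $P_{ZY}=\sum_R\overline{S_{ZR}}\,\theta_R^2S_{RY}$. The first identity follows from $\overline{S_{AR}}S_{RY}=S_{\one R}S_{R,A^{-1}Y}$. Replacing $R$ by $AR$ in the sum gives
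$$P_{ZY}=\theta_A^2\,\xi_Y(A)\overline{\xi_Z(A)}\,P_{Z,A^2Y},$$
which implies the second.

(c) Substitute $DS_{R\one}=\sum_V[F(R):V]\dim(V)$ in the sum for $P_{Z\one}$.
\end{proof}

\subsection{The mean square estimate}
For a character $\xi$ of $U$ and $Z\in\cO(\Z)$, set
$$M_\xi(Z)=\sum_{A\in U}\overline{\xi(A)}\,P_{ZA}\overline{P_{\one A}}.$$
If $W$ has charge $\xi$, then the invertible objects $Y$ contribute $\dim(W)M_\xi(Z)$ to \eqref{nu}. For $W\in\cO(\Z)$ we define two vectors in $\BC^U$,
$$v(W)=\big(\nu^A(W)\big)_{A\in U},\qquad\eta(W)=v(W)-\dim(W)\big(M_{\xi_W}(A)\big)_{A\in U},$$
and we put
$$\E=\sum_{W\in\cO(\Z)}\|\eta(W)\|^2.$$
By Lemma \ref{P}(a), the entry $\nu^A(W)$ has absolute value $1$ if $W\simeq AW^*$, and it is $0$ otherwise. Hence the support of $v(W)$ is either empty or a coset of the stabilizer of $W$ in $U$.

\begin{proposition}\label{estimate}
Let $\kappa,d_0,\delta$ be positive numbers with the following properties:\\
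(i) $|P_{\one A}|\geq\kappa$ for all $A\in U$;\\
(ii) every non-invertible simple object has dimension at least $d_0$;\\
(iii) for every character $\xi$ of $U$ there is an object $C$ of dimension $\delta$, with all simple summands of charge $\xi$, such that $|\chi_Y(C)|\leq2$ for every non-invertible $Y\in\cO(\Z)$.\\
Then
$$\E\leq\frac{|U[2]|}{|U|\kappa^2}\left(\frac{|U|\delta}{D}+\frac{6D}{\delta d_0}\right)^2.$$
\end{proposition}

\begin{proof}
Fix $Z\in\cO(\Z)$ and a character $\xi$, and choose $C$ as in (iii). The rows of $P$ are unit vectors, so \eqref{nu} and the Cauchy--Schwarz inequality give
$$|\nu^Z(C)-\delta M_\xi(Z)|\leq2.$$
By Lemma \ref{P}(a), applied to the summands of $C$, we have $|\nu^Z(C)|\leq\dim\Hom(Z,C\otimes C)$. We bound this dimension with \eqref{verlinde}. Each invertible $Y$ contributes a term of absolute value $\delta^2\dim(Z)/D^2$. The other terms contribute at most $4$ in total, again by Cauchy--Schwarz. Thus
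\begin{equation}\label{Mbound}
\delta|M_\xi(Z)|\leq\frac{|U|\delta^2\dim(Z)}{D^2}+6.
\end{equation}

By Lemma \ref{P}(b), $M_\xi(Z)=\overline{\xi(A)}^{\,2}\xi_Z(A)M_\xi(Z)$ for all $A\in U$. So $M_\xi(Z)$ vanishes unless $\xi^2=\xi_Z$, and this equation has at most $|U[2]|$ solutions $\xi$. Parseval's identity on $U$ and (i) now give
$$|U|\kappa^2\sum_{A\in U}|P_{ZA}|^2\leq\sum_\xi|M_\xi(Z)|^2\leq|U[2]|\max_\xi|M_\xi(Z)|^2.$$
Let $\beta$ be the bound claimed for $\E$. Using \eqref{Mbound} and (ii), we obtain
$$S_{\one Z}^{-2}\sum_{A\in U}|P_{ZA}|^2\leq\beta\qquad\text{for every non-invertible }Z\in\cO(\Z).$$

Finally, the entry of $\eta(W)$ at $A$ is $\sum_{Y\notin U}\overline{S_{WY}}\,P_{AY}\overline{P_{\one Y}}/S_{\one Y}$. Since $S$ is unitary and $P$ is symmetric,
$$\E=\sum_{Y\notin U}|P_{\one Y}|^2\,S_{\one Y}^{-2}\sum_{A\in U}|P_{YA}|^2\leq\beta\sum_Y|P_{\one Y}|^2=\beta.\qedhere$$
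\end{proof}

We will combine this estimate with a refinement of the fact that $\dim(Z)^2$ divides $D^2$.

\begin{lemma}\label{divide}
Suppose $Z\in\cO(\Z)$ has trivial stabilizer in $U$. Then $f=D^2/(|U|\dim(Z)^2)$ is an algebraic integer. If some $A\in U$ of order two has trivial charge and satisfies $\xi_Z(A)=-1$, then $f/2$ is an algebraic integer.
\end{lemma}

\begin{proof}
By orthogonality of the rows of $S$,
$$\sum_{Y:\ \xi_Y=1}|\chi_Z(Y)|^2=\frac1{|U|S_{\one Z}^2}\sum_{A\in U}\sum_YS_{AZ,Y}\overline{S_{ZY}}=f.$$
In the second case $A$ permutes the simple objects of trivial charge, and $\chi_Z(AY)=-\chi_Z(Y)$. Its fixed points contribute zero to the left side, and the other terms come in equal pairs.
\end{proof}

\section{The center of a near-group category}

Here we describe the simple objects of the center. Descriptions of this kind appear in \cite{I2,EG,O2,L,Sc}, and \cite{SWY} is devoted to these centers. We prove the statements that we use.

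\subsection{Tube algebras}
Let $\C$ be a spherical fusion category with positive dimensions, and put $D=\dim(\C)$ and $\Z=\Z(\C)$. The tube algebra of an invertible object $g$ is
$$\T_g=\bigoplus_{V\in\cO(\C)}\Hom(V\otimes g,g\otimes V).$$
The product of the summands for $V$ and $V'$ lies in the summands for the constituents of their tensor product. For $g=\one$ it is the complexified Grothendieck ring. We recall three standard properties \cite{I1,Mu}.

(T1) The algebra $\T_g$ is semisimple. Its simple modules are the nonzero spaces $\Hom(g,F(W))$ with $W\in\cO(\Z)$. For invertible $g,h$ we have
$$\sum_W[F(W):g][F(W):h]=\sum_V\dim\Hom(V\otimes g,h\otimes V).$$

(T2) The component $\tr(t)$ of $t\in\T_g$ at $V=\one$ is
$$\tr(t)=\sum_W\frac{\dim(W)}D\,\Tr\big(t\mid\Hom(g,F(W))\big).$$

(T3) For $Y\in\Z$, the half-braiding $F(Y)\otimes g\to g\otimes F(Y)$, traced over the multiplicity spaces of $F(Y)$, gives an element $\omega_Y\in\T_g$. It acts on $\Hom(g,F(W))$ by $\chi_W(Y)$. For $g=\one$ it is the class of $F(Y)$. The identity morphism of $g\otimes g$, viewed in $\T_g$, acts by $\theta_W^{\pm1}$.

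\subsection{The simple objects}\label{simples}
Let $\C$ be a near-group category with fusion rule $(G,mn)$, where $n=|G|$ and $m\geq1$. Recall that $G$ is abelian. By \cite{T1} we may replace $\C$ by a Galois conjugate and assume that it is spherical with positive dimensions. Put
$$\Delta=n(m^2n+4),\qquad d=\dim(X)=\frac{mn+\sqrt\Delta}2,\qquad\delta=2+md.$$
Then $d$ is irrational, $d>mn$, and
$$D=n+d^2=n\delta=d\sqrt\Delta.$$
The object $X$ generates a module category of rank one over the pointed subcategory. Hence that subcategory has trivial associator and is equivalent to $\Rep(\widehat G)$.

\begin{lemma}\label{objects}
The simple objects of $\Z$ are the following:\\
(a) one object $C_{g,h}=C_{h,g}$ for each pair $g\neq h$ in $G$, with $F(C_{g,h})\simeq g\oplus h\oplus mX$;\\
(b) two objects $B_g^\pm$ for each $g\in G$, with equal twists, where $F(B_g^\pm)\simeq g\oplus b_g^\pm X$ and $b_g^++b_g^-=m$;\\
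(c) a set $J$ of objects $Z$ with $F(Z)\simeq\gamma_ZX$.
\end{lemma}

\begin{proof}
The algebra $\T_g$ has a basis consisting of elements $t_h$ for $h\in G$ and one more element $t_X$. The $t_h$ span a subalgebra $\T_g^0\cong\BC[G]$, and $\BC t_X$ is a bimodule over it. If the left and right actions on $t_X$ were by different characters, then $\BC t_X$ would be a nonzero nilpotent ideal. So they are by the same character $\psi_g$, and $\T_g$ is commutative. In particular $[F(W):g]\leq1$ for all simple $W$.

Let $p_\psi\in\T_g^0$ be the idempotent of a character $\psi$. It is primitive in $\T_g$ if $\psi\neq\psi_g$, and it is a sum of two primitive idempotents if $\psi=\psi_g$. Since $\tr(p_\psi)=1/n$, (T2) shows that the simple objects belonging to $p_\psi$ have total dimension $D/n=2+md$. As $d$ is irrational, the image of their direct sum under $F$ consists of two invertible objects and $m$ copies of $X$.

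For $\psi\neq\psi_g$ we get a simple object with image $g\oplus h\oplus mX$ and $h\neq g$. By (T1), exactly one simple object contains both $g$ and $h$, which gives (a). For $\psi=\psi_g$ we get (b). The twists agree by (T3), because the identity of $g\otimes g$ lies in $\T_g^0$.
\end{proof}

Put $C_{g,g}=B_g^+\oplus B_g^-$. For fixed $g$, the $n$ objects $C_{g,h}$ have dimension $\delta$ and correspond to the $n$ characters of $\T_g^0$. We have $C_{0,0}=\one\oplus B$ with $F(B)\simeq\one\oplus mX$. Thus $F$ identifies $U$ with the subgroup $\{g\mid b_g^+b_g^-=0\}$ of $G$. We write $A_g$ for the object lying over $g\in U$, and we put
$$\iota=[G:U].$$

By (T3), the elements $\omega_A$ for $A\in U$ span a copy of $\BC[U]$ in $\T_g^0$, over which $\T_g^0$ is free of rank $\iota$. Therefore $B_g^+$ and $B_g^-$ have the same charge, and
\begin{equation}\label{charges}
\text{for fixed $g$, each character of $U$ is the charge of exactly $\iota$ objects $C_{g,h}$.}
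\end{equation}

Now take $g=0$, and let $\psi$ be the character of $G$ corresponding to $C_{0,h}$. It is trivial for $h=0$. Computing $\tr(p_\psi\omega_Y)$ directly and by (T2) gives
\begin{equation}\label{row}
\chi_Y(C_{0,h})=\frac{\delta}{\dim(Y)}\sum_{g\in G}[F(Y):g]\,\psi(g)\qquad(Y\in\cO(\Z)).
\end{equation}

\subsection{Most invertible objects lift to the center}

\begin{lemma}\label{lift}
Assume $n\geq m^2$.\\
(a) If $g\notin U$, then $b_g^+=b_g^-=m/2$.\\
(b) $|\chi_Y(C_{0,h})|\leq2$ for every $h\in G$ and every non-invertible $Y\in\cO(\Z)$.\\
(c) $\iota\leq m^2$.
\end{lemma}

\begin{proof}
(a) Write $b^\pm=b_g^\pm$. By \eqref{row}, $\chi_{B_g^+}(C_{0,0})=\delta/(1+b^+d)$, so this number is an algebraic integer. Taking norms, $1+nb^+b^-$ divides $m^2n+4$. We have
$$m^2n+4=4(1+nb^+b^-)+n(b^+-b^-)^2,$$
so $1+nb^+b^-$ divides $(b^+-b^-)^2$. Since $b^+b^-\geq1$ and $n\geq m^2$, this forces $b^+=b^-$.

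(b) By Lemma \ref{objects} and (a), a non-invertible simple object $Y$ has dimension at least $\frac\delta2\sum_g[F(Y):g]$. Apply \eqref{row}.

(c) For $g\in G$, the half-braiding of $B$ with $g$ acts on the summand $\BC^m\otimes X$ of $F(B)$ as $\pi(g)\otimes t_X$, where $\pi(g)\in GL_m(\BC)$ and $t_X\in\T_g$. Half-braidings are multiplicative, so $\pi$ is a projective representation of $G$. The coefficient of $t_X$ in $\omega_B\in\T_g$ is $\Tr\pi(g)$.

Let $g\notin U$. By (a) and \eqref{row}, $\omega_B$ acts by the same scalar on the modules of $B_g^+$ and $B_g^-$. Every element of $\T_g^0$ does so too, but $t_X$ does not. Hence $\Tr\pi(g)=0$. After rescaling and conjugating $\pi$ to make it unitary, Schur orthogonality gives
$$n\leq\sum_{g\in G}|\Tr\pi(g)|^2\leq|U|m^2.\qedhere$$
\end{proof}

\section{Finiteness for fixed multiplicity}

We now prove Theorems \ref{bound} and \ref{finite}. Keep the notation of section \ref{simples}, and assume that $m\geq3$, or that $m=2$ and $n$ is even. Let $\tau$ be the order of the $2$-torsion of $G$, so that $|2G|=n/\tau$.

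Until the end of section \ref{proofbound} we assume, for a contradiction, that
\begin{equation}\label{large}
n/\tau>400m^4.
\end{equation}
In particular $n\geq m^2$, $\tau<n/6400$ and $\tau<d/12800$. These inequalities justify the numerical constants below.

\subsection{An upper bound for $\E$}
Let $h\in U$. By Theorem \ref{NS}, $\nu_\C^{A_h}(X)$ is a root of unity. For $g\in G$, the number $\nu_\C^{A_h}(g)$ is a root of unity if $2g=h$ and is zero otherwise. So Lemma \ref{P}(c) gives
\begin{equation}\label{PA}
d-\tau\leq D\,|P_{\one A_h}|\leq d+\tau.
\end{equation}
We may therefore apply Proposition \ref{estimate} with $\kappa=(d-\tau)/D$ and $d_0=d$. Its condition (iii) holds for the objects $C_{0,h}$, by \eqref{charges} and Lemma \ref{lift}(b). Since $D=n\delta$, $|U|=n/\iota$ and $d>mn$, we get
\begin{equation}\label{upper}
\E\leq\frac{\tau\iota}n\cdot\frac{n^2(2+md)^2}{(d-\tau)^2}\left(\frac1\iota+\frac6m\right)^2\leq1.01\,\frac{n\tau(m+6\iota)^2}{\iota}.
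\end{equation}

\subsection{All invertible objects lift to the center}

\begin{lemma}\label{iota}
Under the assumption \eqref{large}, we have $U=G$.
\end{lemma}

\begin{proof}
Suppose $\iota\geq2$. Let $u\in U$, and let $C=C_{g,h}$ with $g\neq h$ and $g+h=u$. Then $A_uC^*\simeq C$ by Lemma \ref{objects}, so $|\nu^{A_u}(C)|=1$. On the other hand, Lemma \ref{P}(b), \eqref{PA} and $D>d^2$ give
$$\delta\,|M_{\xi_C}(A_u)|\leq\frac{\delta|U|(d+\tau)^2}{D^2}=\frac{(d+\tau)^2}{\iota D}\leq0.501.$$
Thus $\|\eta(C)\|\geq0.499$. There are at least $|U|(n-\tau)/2$ such objects $C$, so $\E\geq0.12\,n^2/\iota$. Comparing with \eqref{upper} and using Lemma \ref{lift}(c), we find
$$n/\tau\leq9(m+6\iota)^2\leq9(m+6m^2)^2<400m^4.$$
This contradicts \eqref{large}.
\end{proof}

\subsection{Proof of Theorem \ref{bound}}\label{proofbound}
From now on $U=G$. Call $C_{g,h}$ \emph{regular} if $2g\neq2h$. For a regular object, $A_uC_{g,h}^*\simeq C_{g,h}$ holds only for $u=g+h$. Hence $v(C_{g,h})$ has exactly one nonzero entry.

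If $m\geq3$, call every charge \emph{admissible}. If $m=2$, fix $u_0\in G$ of order two, and call $\xi$ admissible if $\xi(A_{u_0})=-1$. For $g\neq0$ we have $A_gC_{0,-g}\simeq C_{0,-g}^*$, so the charge of every $A_g$ is a square. Therefore $\xi_{A_g}(A_{u_0})=1$ for all $g$. By the symmetry of $S$, the object $A_{u_0}$ has trivial charge.

\begin{lemma}\label{gap}
Let $Z\in J$ and a regular object $C$ have the same admissible charge. Then
$$\frac{\|\eta(Z)\|}{\dim(Z)}+\frac{\|\eta(C)\|}{\delta}\geq\frac{0.999}{(m+1)\delta}.$$
\end{lemma}

\begin{proof}
Put $s=\delta/\dim(Z)=(m+2/d)/\gamma_Z$. Since the charges agree,
$$\frac{\eta(Z)}{\dim(Z)}-\frac{\eta(C)}\delta=\frac{s\,v(Z)-v(C)}\delta.$$
So it suffices to show that $\|s\,v(Z)-v(C)\|\geq0.999/(m+1)$.

If $v(Z)$ vanishes at the nonzero entry of $v(C)$, this norm is at least $1$. Otherwise it is at least $|s-1|$. If in addition $v(Z)$ has a second nonzero entry, the norm is at least $\max(s,|s-1|)\geq1/2$.

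In the remaining case $v(Z)$ has exactly one nonzero entry, so $Z$ has trivial stabilizer. By Lemma \ref{divide},
$$\frac{D^2}{n\dim(Z)^2}=\frac{m^2n+4}{\gamma_Z^2}$$
is an integer, and it is even if $m=2$. If $\gamma_Z=m$, this number equals $n+4/m^2$. That is not an integer for $m\geq3$, and it is odd for $m=2$. Hence $\gamma_Z\neq m$, and $|s-1|\geq(1-2/d)/(m+1)$.
\end{proof}

Fix an admissible charge $\xi$, and let $c_\xi$ be the number of regular objects of charge $\xi$. By \eqref{charges}, for each $g$ exactly one object $C_{g,h}$ has charge $\xi$. Suppose that $h=g$ for exactly $e$ values of $g$. Then $(n-e)/2$ of the objects in Lemma \ref{objects}(a) have charge $\xi$, and so $c_\xi\leq(n-e)/2$. The component of charge $\xi$ has dimension $D^2/n=n\delta^2$. Therefore
$$\sum_{Z\in J,\ \xi_Z=\xi}\dim(Z)^2\geq n\delta^2-e\delta^2-\frac{n-e}2\,\delta^2\geq c_\xi\delta^2.$$
Assume $c_\xi>0$. Let $\alpha$ be the minimum of $\|\eta(Z)\|/\dim(Z)$ over $Z\in J$ of charge $\xi$. Let $\alpha'$ be the minimum of $\|\eta(C)\|/\delta$ over regular $C$ of charge $\xi$. By Lemma \ref{gap}, the objects of charge $\xi$ contribute to $\E$ at least
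$$c_\xi\delta^2(\alpha^2+\alpha'^2)\geq\frac{c_\xi}2\left(\frac{0.999}{m+1}\right)^2.$$

It remains to count regular objects. If $m\geq3$, then $\sum_\xi c_\xi=n(n-\tau)/2$. If $m=2$, there are $n/2$ admissible charges. Each has $e=0$, because $C_{g,g}$ has the charge of $A_g$. So $n^2/4$ of the objects in Lemma \ref{objects}(a) have admissible charge, and fewer than $n\tau/2$ of them fail to be regular. In both cases the sum of $c_\xi$ over admissible charges is at least $0.249\,n^2$. Hence
$$\E\geq\frac{0.12\,n^2}{(m+1)^2}.$$
Comparing with \eqref{upper} for $\iota=1$ gives
$$n/\tau\leq9(m+1)^2(m+6)^2\leq324m^4.$$
This contradicts \eqref{large} and proves the theorem. \hfill$\square$

\subsection{Proof of Theorem \ref{finite}}
Fix $m$. We now know that $n/\tau\leq400m^4$, and we must bound $n$. We first restrict the field $K=\BQ(\sqrt\Delta)$. As in \cite{O2,L,Sc}, we use the fact that a square root is hard to write as a sum of few roots of unity.

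The Frobenius--Schur indicator of $g\in G$ is $1$ if $2g=0$ and is $0$ otherwise. The indicator of $X$ is $\pm1$. We have
$$\frac1D=\frac1{2n}-\frac m{2\sqrt\Delta},\qquad\frac dD=\frac1{\sqrt\Delta}.$$
So Lemma \ref{P}(c) gives
\begin{equation}\label{gauss}
\sum_{Y\in\cO(\Z)}S_{\one Y}^2\theta_Y^2=\frac{\tau\pm d}D=\frac\tau{2n}-\frac{m\tau\mp2}{2\sqrt\Delta}.
\end{equation}
The number $S_{\one Y}^2$ equals $1/n^2$ for the objects in Lemma \ref{objects}(a), and it equals $\gamma_Y^2/\Delta$ for $Y\in J$. The objects $B_g^\pm$ have equal twists, and
$$S_{\one B_g^\pm}=\frac1{2n}\pm\frac{b_g^+-b_g^-}{2\sqrt\Delta},$$
so the sum of the squares of these two numbers is rational. Thus the left side of \eqref{gauss} is a convex combination of roots of unity with rational coefficients.

Let $p$ be an odd prime ramified in $K$. Choose $N$ so that $\BQ(\zeta_N)$ contains $K$ and all twists. Let $I\subseteq(\BZ/N\BZ)^\times$ be the inertia group at $p$. An element $a\in I$ multiplies $\sqrt\Delta$ by the Legendre symbol $(\frac ap)$. For an $N$-th root of unity $\zeta$, the average of $(\frac ap)\zeta^a$ over $I$ is zero or a normalized quadratic Gauss sum. So it has absolute value at most $\sqrt p/(p-1)$. Apply this twisted average to \eqref{gauss}. Since $m\tau-2\geq\tau$ and $\sqrt\Delta\leq(m+1)n$, we get
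$$\frac{\sqrt p}{p-1}\geq\frac{m\tau-2}{2\sqrt\Delta}\geq\frac{\tau}{2(m+1)n}\geq\frac1{800(m+1)m^4}.$$
Hence $p$ is bounded, and only finitely many fields $K$ can occur.

Fix one of them, with fundamental unit $\varepsilon_0>1$. The number $\varepsilon=1+md$ is a unit of $K$ with $\varepsilon+\varepsilon^{-1}=m^2n+2$. So $\varepsilon=\varepsilon_0^j$ for some $j\geq1$, and
$$m^2n=|N_{K/\BQ}(\varepsilon_0^j-1)|.$$
Choose a positive power $\varepsilon_1$ of $\varepsilon_0$ with $\varepsilon_1\equiv1\pmod4$. Then $\varepsilon_0^j-1$ divides $\varepsilon_1^j-1$. At each prime above $2$, the latter has the same valuation as $j(\varepsilon_1-1)$. So the $2$-part of $m^2n$ is at most $c_Kj^2$, where $c_K=|N_{K/\BQ}(\varepsilon_1-1)|$. The odd part of $m^2n$ is at most $m^2|2G|\leq400m^6$. Therefore
$$\varepsilon_0^j\leq2+400\,c_Km^6j^2.$$
This bounds $j$, and hence $n$. Finally, each fusion rule is realized by only finitely many categories, by Ocneanu rigidity \cite{ENO}. \hfill$\square$

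\section{An infinite series of multiplicity two}

We turn to Proposition \ref{two}. The construction is Izumi's \cite[Section 12]{I3}, who gave it for unitary categories. We give an algebraic argument, since the categories to which we apply it are not constructed as unitary ones.

\subsection{The categories of Radchenko and Wheeler}
In a near-group category, choose isomorphisms $l_g:g\otimes X\to X$ and $r_h:X\otimes h\to X$. The equation
$$l_g\circ(1\otimes r_h)=\langle g,h\rangle\,r_h\circ(l_g\otimes1)$$
defines a bicharacter of $G$. Up to inversion, it is the bicharacter from which the category is built in Izumi's construction \cite{I2}.

Let $\gamma\in SL_2(\BZ)$ have trace $N+2>2$ and positive lower left entry. Radchenko and Wheeler \cite{RW} construct a near-group category $\C_\gamma$ with fusion rule $(G_\gamma,N)$, where $G_\gamma=\BZ^2/\BZ^2(\gamma-1)$ has order $N$. Its bicharacter is
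$$\langle u,u'\rangle=\exp\big(\pm2\pi i\det(u\gamma-u,u')/N\big).$$

Since $m=1$, Lemma \ref{objects} shows that every $g\in G_\gamma$ lifts to an invertible object $A_g$ of the center. The half-braiding of $A_g$ with $X$ is a multiple of $r_g^{-1}l_g$. Its naturality with respect to $l_g$ shows that the braiding of $A_g$ with itself is the scalar $\langle g,g\rangle$.

\subsection{Proof of Proposition \ref{two}}
Write $G=\BZ/a\BZ\times\BZ/b\BZ$ with $a\mid b$, and let $n=ab$. Then $b/a\equiv n\equiv3\pmod4$, so $y=(2b-1+b/a)/2$ is even. Put
$$\gamma=1+2a\begin{pmatrix}1&y\\2&2b-1\end{pmatrix}.$$
This matrix has determinant $1$ and trace $4n+2$, and $\gamma\equiv-1\pmod4$. The group $G_\gamma$ is $\BZ/2a\BZ\times\BZ/2b\BZ$. Its $2$-part $H=nG_\gamma$ has order $4$, and $G_\gamma/H\cong G$. For $u\in\BZ^2$ we have
$$\langle nu,nu\rangle=\exp\big(\pm2\pi i\,n\det(u\gamma,u)/4\big)=1.$$
So the objects $A_h$ with $h\in H$ form a Tannakian subcategory $\Rep(\widehat H)$ of the center, and this subcategory embeds in $\C_\gamma$.

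Let $\C'$ be the de-equivariantization of $\C_\gamma$ by it \cite[Section 8.23]{EGNO}. There is a dominant tensor functor $\Phi:\C_\gamma\to\C'$ with
$$\Hom(\Phi(V),\Phi(V'))\cong\bigoplus_{h\in H}\Hom(V,V'\otimes h).$$
The objects $\Phi(g)$ form the group $G$, and $\End(\Phi(X))$ has dimension $4$. The group $\widehat H$ permutes the simple summands of $\Phi(X)$ transitively. So $\Phi(X)$ is either twice a simple object $X'$, or a sum of four simple objects of equal Frobenius--Perron dimension.

The Frobenius--Perron dimension $d$ of $X$ satisfies $d^2=4n+4nd$. Thus $d/4$ has norm $-n/4$ and is not an algebraic integer, which excludes the second case. Applying $\Phi$ to the decomposition of $X\otimes X$ and dividing by $4$ gives
$$X'\otimes X'\simeq\bigoplus_{g\in G}g\oplus2nX'.$$
Hence $\C'$ is a near-group category with fusion rule $(G,2n)$. \hfill$\square$

\section{Haagerup--Izumi categories}

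In this last section we prove Theorem \ref{HI}. Let $\C$ be as in its statement, with the spherical structure that has positive dimensions, and let $n=|G|$. Assume, for a contradiction, that $n>2(m+1)(m+6)$. In particular $n>72$. Now $d=\dim(X)$ satisfies $d^2=1+mnd$, so it is irrational and $d>mn$. Put
$$\delta=1+d^2=2+mnd=d\sqrt{m^2n^2+4}.$$
Then $D=\dim(\C)=n\delta$.

\subsection{The center}
Since $n$ is odd, conjugation by $G$ permutes the objects $g\otimes X$ transitively. So they have a common Frobenius--Schur indicator $\pm1$, and they occur in $F(Y)$ with a common multiplicity $\gamma_Y$ for each $Y\in\cO(\Z)$. If $o(Y)$ denotes the number of invertible summands of $F(Y)$, then
$$\dim(Y)=o(Y)+\gamma_Ynd.$$
Let $J$ be the set of simple objects with $o(Y)=0$.

For $g\neq0$, the algebra $\T_g$ is a twisted group algebra of $G$. By (T2), a simple object containing $g$ therefore has dimension an integer multiple of $\delta$. In $\T_0$, the idempotent $p_\psi$ is primitive for $\psi\neq1$, and it belongs to an object of dimension $\delta$. The idempotent $p_1$ belongs to two simple objects $\one$ and $B$, with $\dim(B)=\delta-1$. Consequently $U$ is trivial, and
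\begin{equation}\label{HIdim}
\dim(Y)=o(Y)\,\delta/2\qquad\text{for all }Y\notin J\cup\{\one,B\}.
\end{equation}

Applying (T2) to the unit of each $\T_g$ gives $\sum_Yo(Y)\dim(Y)=nD$. Together with \eqref{HIdim}, this shows that the objects outside $J$ have total squared dimension at most $\delta^2(n^2+1)/2$. Thus
\begin{equation}\label{HImass}
\sum_{Z\in J}\dim(Z)^2\geq\frac{n^2-1}2\,\delta^2.
\end{equation}

\subsection{Proof of Theorem \ref{HI}}
As in \eqref{row}, we have $\chi_Y(\one\oplus B)=\delta\,o(Y)/\dim(Y)$. This lies in $[0,2]$ for $Y\neq\one$. By Lemma \ref{P}(c), $DP_{\one\one}=1\pm nd$. So Proposition \ref{estimate} applies with $C=\one\oplus B$, $\kappa=(nd-1)/D$ and $d_0=nd$, and it gives
$$\E\leq\frac{D^2}{(nd-1)^2}\left(\frac1n+\frac6d\right)^2\leq1.01\,(m+6)^2.$$

Let $Z\in J$. The number $D^2/\dim(Z)^2=(m^2n^2+4)/\gamma_Z^2$ is an integer by Lemma \ref{divide}. Since $m\geq3$, this implies $\gamma_Z\neq m$. Put
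$$s=\frac\delta{\dim(Z)}=\frac{m+2/(nd)}{\gamma_Z},\qquad s_0=\delta|P_{\one\one}|^2=\frac{(d\pm1/n)^2}{1+d^2}.$$
Then $|s-1|\geq(1-2/(nd))/(m+1)$ and $|s_0-1|\leq3/(nd)$. The number $\nu^\one(Z)$ has absolute value $0$ or $1$, so
$$\frac{\delta\,|\eta(Z)|}{\dim(Z)}=|s\,\nu^\one(Z)-s_0|\geq\frac{0.99}{m+1}.$$
By \eqref{HImass} we get $\E\geq0.48\,n^2/(m+1)^2$. The two bounds for $\E$ give $n\leq1.5(m+1)(m+6)$, a contradiction. \hfill$\square$

\end{document}
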